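\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\lambda}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tY}{\tilde Y}
\newcommand{\cin}{c_{\rm in}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sinc}{sinc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]

\title{Gaussian Speckle for the Fractional It\^o-Schr\"odinger Equation}
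\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The fractional It\^o-Schr\"odinger equation is a paraxial model for waves in random media with long-range dependence along the propagation axis. We prove that its solutions turn into fully developed speckle at long distances. This holds for every Hurst index $H\in(1/2,1)$, in every transverse dimension $d\geq2$, and for a fixed medium of arbitrary strength. After a distance $T$, a plane wave observed at the scale $T^{-1/(1+2H)}$ converges in law to a circular complex Gaussian field, with spectral density proportional to $\exp(-|P|^{1+2H}/b_H)$. For a beam, the energy distribution becomes deterministic, and the Gaussian statistics can be read off a single realization. The model has no closed moment equations. We condition on the part of the noise that carries the memory, and we control its effect by the von Neumann entropy that the other part produces.
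\end{abstract}

\section{Introduction}

A laser beam that has crossed a thick layer of turbulent atmosphere breaks up into a fine pattern of bright and dark spots. In optics, acoustics and imaging, this speckle is modeled by a circular complex Gaussian field, so that its intensity is exponentially distributed \cite{Ish}. The assertion that propagation over a long distance really produces such a field is known as the Gaussian conjecture.

The conjecture is usually studied in the paraxial regime. When the correlations of the medium are integrable, the wave equation reduces there to the It\^o-Schr\"odinger equation \cite{BCF,DP,GS09}, whose moments solve closed equations. Garnier and S{\o}lna \cite{GS16} used them to analyze the fourth moment in a weak-coupling scaling. Bal and Nair proved the conjecture in such a scaling, first for the It\^o-Schr\"odinger equation \cite{BN1} and then for the paraxial equation with short-range correlations \cite{BN2}. There the coupling tends to zero, and the number of scattering events grows like a power of its iterated logarithm. Gaussian limits in the Fourier domain, also at weak coupling, are obtained in \cite{BKR,GK}.

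Less is known when the correlations are not integrable. Gomez and Pinaud \cite{GP} showed that long-range dependence along the axis leads from the wave equation to a Schr\"odinger equation driven by fractional noise. Long-range dependence is also known to produce random phases and anomalous decoherence \cite{BKR,BGS,Gom,GR}. These works do not say what a solution of the fractional equation looks like at long distances. The noise is neither Markovian nor a semimartingale, and there is no a priori reason for a wave in such a medium to forget its past.

We answer this question here. The equation is
\begin{equation}\label{eq}
d\psi(t,x)=\frac i2\Delta\psi(t,x)\,dt+i\psi(t,x)\,dW(t,x),\qquad t>0,\quad x\in\R^d,
\end{equation}
where $t$ is the propagation distance, $W$ is a fractional Brownian field in $t$ with index $H\in(1/2,1)$, and $d=2$ in the physical case. The field $W$ is fixed, and the only asymptotic parameter is the final distance $T$. We set
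\[
\gamma:=2H-1,\qquad \la:=T^{1/(2+\gamma)},\qquad L:=\la T .
\]
These scales come from the heuristic of stochastic acceleration \cite{GFZ,Ros}. A wave with transverse wavevector $p$ is scattered at a rate of order $|p|^{-\gamma}$, and each event changes $p$ by an amount of order one. Thus $|p|$ should reach the size $\la$ given by $\la^2=T\la^{-\gamma}$, and a beam should reach the width $L$. We prove that the energy has a deterministic profile at the scale $L$, and that the field is Gaussian at the scale $1/\la$.

There are two main difficulties. The wave is scattered about $\la^2$ times, which is far beyond the reach of a Born expansion. Moreover, $p$ starts in the region $|p|\sim1$, where the medium is strong and its memory matters, and for $d=2$ it keeps returning to that region. One entropy inequality deals with both points.

Section \ref{main} contains the assumptions and the theorems, and Section \ref{outline} reduces the proofs to three propositions. Sections \ref{exist} and \ref{block} provide a priori bounds and estimates over short distances. The propositions are proved in Sections \ref{secmem}--\ref{secloc}, and the theorems in Sections \ref{secbeam} and \ref{secplane}.

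\section{Preliminaries and main results}\label{main}

We write $p=-i\nabla$, and $\Op(a)$ for the Weyl quantization of $a(x,p)$. The $L^2$ norm and the operator norm are denoted by $\|\cdot\|$, and the Schatten norms by $\|\cdot\|_m$. The Schwartz space $\cS$ carries the norms $|\psi|_k=\sum_{|\alpha|+|\alpha'|\leq k}\|x^\alpha p^{\alpha'}\psi\|$. The macroscopic variables are $X=x/L$ and $P=p/\la$. We fix a smooth radial cutoff $0\leq\theta\leq1$, equal to one on $B(0,1)$ and supported in $B(0,2)$, and a real $\zeta\in C_c^\infty(\R^d)$ with $\sum_{k\in\mathbb Z^d}\zeta^2(\cdot-k)=1$.

\subsection{Assumptions}

\paragraph{The random field.} Let $d\geq2$. The field $W$ is real, centered and Gaussian, with
\[
\E[W(t,x)W(t',x')]=R(x-x')\int_0^t\!\!\int_0^{t'}c(s-s')\,ds\,ds',\qquad c(\sigma):=H\gamma|\sigma|^{\gamma-1}.
\]
Here $R(x)=\int e^{iq\cdot x}\hat R(q)dq$, where $\hat R\geq0$ is smooth, radial and compactly supported, and $\hat R(0)>0$. By scaling we may suppose that the support lies in $B(0,1)$. The size of $\hat R$ is arbitrary. The Fourier transform of $c$ is $c_H|\omega|^{-\gamma}$, with $c_H=\Gamma(2H+1)\sin(\pi H)$.

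The derivation in \cite{GP} assumes a random transverse spectral measure of finite total variation, and yields a mixture of Gaussian fields. We take \eqref{eq} with the stationary Gaussian field above as our starting point.

\paragraph{The incident wave.} A \emph{beam} is a solution with $\psi(0)=f_0$ (narrow beam) or $\psi(0)=L^{-d/2}f_0(\cdot/L)$ (wide beam), where $f_0\in\cS$ and $\|f_0\|=1$. We set $\mu_0=\delta_{(0,0)}$ in the first case and $\mu_0=|f_0(X)|^2dX\otimes\delta_0(dP)$ in the second.

Solutions are pathwise, as in \cite{GP,Pin}. They are H\"older continuous in $\cS$ with an exponent larger than $1/2$, and \eqref{eq} holds with a Young integral. Their unitary propagator $U(t,s)$ is constructed in Section \ref{exist}. The \emph{plane wave} is the solution with initial value $1$, that is
\begin{equation}\label{plane}
u(t):=\sum_{k\in\mathbb Z^d}U(t,0)\,\zeta^2(\cdot-k).
\end{equation}

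\subsection{The limiting diffusion}

For $P\neq0$, define the scattering measure, its mass and the diffusion matrix by
\[
\pi_P(dq):=c_H|q\cdot P|^{-\gamma}\hat R(q)dq,\qquad \Sigma(P):=\pi_P(\R^d),\qquad D(P):=\frac12\int q\otimes q\,\pi_P(dq).
\]
By symmetry, $|P|^\gamma D(P)$ has a constant eigenvalue $D_\parallel>0$ along $P$ and a constant eigenvalue $D_\perp>0$ across $P$. Let
\[
\cA:=P\cdot\nabla_X+\nabla_P\cdot D(P)\nabla_P,\qquad b_H:=(2+\gamma)^2D_\parallel=\frac{(1+2H)^2c_H}2\int|q_1|^{3-2H}\hat R(q)dq .
\]
The domain $\cD$ of $\cA$ consists of the compactly supported functions that are smooth for $P\neq0$ and are smooth functions of $(X,|P|^{2+\gamma})$ near $P=0$.

\begin{lem}\label{diff}
The martingale problem for $(\cA,\cD)$ is well posed. Let $\mu_t$ be the law at time $t$ of the solution $(X_t,P_t)$ started from $\mu_0$. Then $(\mu_t)$ is the only family of probability measures such that
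\begin{equation}\label{FP}
\mu_t(a)=\mu_0(a)+\int_0^t\mu_s(\cA a)\,ds,\qquad a\in\cD .
\end{equation}
If $P_0=0$, then $P_1$ has the density $f_*(P):=C\exp(-|P|^{1+2H}/b_H)$.
\end{lem}

\begin{proof}
The operator is local, so solutions are continuous and $X_t=X_0+\int_0^tP_sds$. The process $|P_t|^{2+\gamma}$ is $b_H/2$ times a squared Bessel process of dimension $2d/(2+\gamma)$, which gives $f_*$. The rest is the usual skew product \cite[Section 7.15]{IM}. Given the radial path, the direction $P_t/|P_t|$ is, on each interval where $P_t\neq0$, a spherical Brownian motion with clock $2D_\perp\int|P_t|^{-2-\gamma}dt$. This clock diverges at the beginning of every excursion from $0$. On such an excursion the direction is therefore a stationary spherical Brownian motion, independent of the past. This constructs the process and determines its law.

Finally, $\cD$ is a dense subalgebra of $C_0(\R^{2d})$, and $\cA:\cD\to C_0(\R^{2d})$ satisfies the positive maximum principle. Under these conditions, well-posedness implies uniqueness for \eqref{FP} \cite[Proposition 4.9.19]{EK}.
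\end{proof}

\subsection{Main results}

For a finite measure $F$ on $\R^d$, let $\cG_F$ be the centered complex Gaussian field with
\[
\E\big[\cG_F(y)\overline{\cG_F(y')}\big]=\int e^{iP\cdot(y-y')}F(dP),\qquad \E\big[\cG_F(y)\cG_F(y')\big]=0 .
\]

\begin{thm}[Gaussian speckle for a plane wave]\label{th1}
As $T\to\infty$, the finite-dimensional distributions of $y\mapsto u(T,y/\la)$ converge to those of $\cG_{f_*}$. In particular, $|u(T,x)|^2$ converges in law to an exponential variable of mean one. Moreover,
\[
\lim_{T\to\infty}\E\big[u(T,y/\la)\overline{u(T,0)}\big]=\int e^{iP\cdot y}f_*(P)\,dP .
\]
\end{thm}

For a beam, let $\mu^\la_t$ be the Husimi measure of $\psi(tT)$, built on coherent states of unit width and written in the variables $(X,P)$. It is a random probability measure.

\begin{thm}[Self-averaging and Gaussian speckle for a beam]\label{th2}
The following holds as $T\to\infty$.
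\begin{enumerate}
\item The measure $\mu^\la_1$ converges weakly to $\mu_1$ in probability, and $\mu_1$ has the form $dX\,F_X(dP)$.
\item For all $y_1,\dots,y_n\in\R^d$, $g\in C_c(\R^d)$ and $\Phi\in C_b(\mathbb C^n)$, we have in probability
\[
\int g(X)\,\Phi\Big(\big(L^{d/2}\psi(T,LX+y_i/\la)\big)_{i\leq n}\Big)dX\longrightarrow\int g(X)\,\E\,\Phi\Big(\big(\cG_{F_X}(y_i)\big)_{i\leq n}\Big)dX .
\]
\end{enumerate}
\end{thm}

There is no expectation on the left-hand side in the second item. One picture of the beam thus displays the Gaussian law, with a deterministic envelope. The Hurst index remains visible in the speckle size and in the shape of $f_*$, which would be Gaussian for $H=1/2$. The theorems concern convergence in law, and we do not claim the convergence of moments of order higher than two.

\section{Outline of the proof}\label{outline}

\paragraph{Conventions.} We write $\xi\prec\xi'$ if $|\xi|\leq M\xi'$, where every moment of the random variable $M$ is $O(\la^\delta)$ for every $\delta>0$. The property $M\prec1$ is preserved by products, by conditional expectations, and by maxima over polynomially many indices. A quantity is \emph{negligible} if it is $\prec\la^{-k}$ for all $k$. A random $\psi\in\cS$ is \emph{admissible} if $\|\psi\|\leq C$ and $|\psi|_k\prec\la^{Ak}$ for some $A$ and all $k$. Finally, $\ell=\ell(\la)$ is any function with $\ell\to\infty$ and $\ell=\la^{o(1)}$, and the \emph{annulus} is the set $\{\la/\ell\leq|p|\leq\ell\la\}$.

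\paragraph{Splitting the noise.} We use Takenaka's representation \cite{Tak}. Parametrize the intervals $J\subset\R$ by their midpoint $m$ and their length $l$, and let $\mathsf n(dJ)=c_1l^{\gamma-3}dl\,dm$ with $c_1=H\gamma(1-\gamma)(2-\gamma)$. The intervals containing both $s$ and $s'$ have total mass $c(s-s')$. We can therefore write
\[
W(t,x)=\int|J\cap[0,t]|\;w(dJ,x),
\]
where the Gaussian noise $w$ is white in $J$ with intensity $\mathsf n$, and has covariance $R$ in $x$.

Cut $[0,T]$ into blocks $[t_j,t_{j+1}]$, $t_j=j\tau$, where $T/\tau$ is an integer and
\begin{equation}\label{tau}
\tau\sim\la^{\gamma-\kappa},\qquad \kappa:=\gamma(1-\gamma)/8,\qquad \e^2:=\tau\la^{-\gamma}.
\end{equation}
Thus $\e^2\sim\la^{-\kappa}$ is the order of the probability of scattering in one block. The intervals contained in a block form its \emph{inner} noise. All other intervals form the \emph{outer} noise, which carries the whole memory. Let $\cF_j$ be generated by the outer noise and by the inner noise before $t_j$, and let $\E_j=\E[\,\cdot\,|\cF_j]$. The inner noise of $[t_j,t_{j+1}]$ is independent of $\cF_j$.

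\paragraph{Test functions.} For $1/\la\leq\vt\leq1$, we write $a\in S(\vt)$ if $|(\tau\nabla_x,\nabla_p)^\alpha a|\leq C_\alpha\vt^{|\alpha|}$ for all $\alpha$. These are semiclassical symbols with Planck constant $1/\tau$. We freely use the standard facts $\|\Op(a)\|\leq C\sup|a|+o(1)$ and $\Op(a)\Op(b)=\Op(ab)+O(1/\tau)$, as well as pseudolocality. A \emph{test family} with parameter $\vt$ is a family of real symbols $a_t$ such that:
\begin{itemize}
\item $a_t$ and $\la^\gamma\vt^{-2}(\partial_t+p\cdot\nabla_x)a_t$ belong to $S(\vt)$;
\item $a_t=0$ for $|p|\geq\ell\la/6$, and $a_t=a^0(x/L)$ for $|p|\leq6\la/\ell$, where $a^0$ does not depend on $t$ and has bounded derivatives.
\end{itemize}
With $\Omega_q(p):=q\cdot p+|q|^2/2$, define the collision operator and the residuals
\begin{align*}
\cJ a(x,p)&:=c_H\int|\Omega_q(p)|^{-\gamma}\big(a(x,p+q)-a(x,p)\big)\hat R(q)dq,\\
\cR_j(x,p)&:=\int_0^\tau\big((\partial_t+p\cdot\nabla_x+\cJ)a\big)_{t_j+m}(x+mp,p)\,dm .
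\end{align*}
We abbreviate $\psi_j=\psi(t_j)$ and $\langle a\rangle_j=\langle\psi_j,\Op(a)\psi_j\rangle$. The central estimate says that a single realization obeys the linear Boltzmann equation, over as many as $\la^2$ collisions.

\begin{prop}[Memory and fluctuations are negligible]\label{mem}
Let $0\leq t_i\leq t_n\leq T$, and let $\psi$ solve \eqref{eq} on $[t_i,t_n]$, with $\psi_i$ admissible, $\cF_i$-measurable and of norm one. For a test family, set
\[
\cE(a):=\langle a_{t_n}\rangle_n-\langle a_{t_i}\rangle_i-\sum_{j=i}^{n-1}\langle\cR_j\rangle_j,\qquad N:=(t_n-t_i)\la^{-\gamma}\vt^2 .
\]
Then $(\E_i\,\cE(a)^2)^{1/2}\leq M\e(1+N)+C/\ell$ with $M\prec1$. The last term is absent if $a^0=0$.
\end{prop}

The idea is the following. Given the outer noise, the mean density matrix evolves by averages of unitary conjugations. Its entropy increases, and cannot exceed $C\log T$. The entropy produced in a block controls the roughness of the state in phase space, and on a smooth state the outer noise has little effect. This use of entropy production is inspired by the method of Guo, Papanicolaou and Varadhan for hydrodynamic limits \cite{GPV}. That noise keeps a quantum evolution classical for long times was shown, in another setting and by other means, in \cite{HRR}.

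The same entropy bound shows that the wave spends little time at low momenta. This leads to the macroscopic limit. From now on, times are rounded to the grid.

\begin{prop}[Kinetic limit]\label{kin}
For a beam and $t\in[0,1]$, the measure $\mu_t^\la$ converges weakly to $\mu_t$ in probability.
\end{prop}

Since $\e$ is a power of $\la$, we can then descend in finitely many steps from the scale $L$ to the scale $\la^\gamma=\la^{-3}L$. Let $\varphi_j:=e^{i(T-t_j)\Delta/2}\psi_j$, and for a function $\eta$ let $\eta^\la:=\la^{3d}\eta(\la^3\cdot)$.

\begin{prop}[Local limit]\label{loc}
The measure $\mu_1$ has the form $dX\,F_X(dP)$. Let $B$ be a ball, $\beta\in C_c^\infty(\R^d\setminus0)$ and $\eta\in C_c^\infty(\R^d)$. For a beam, if $(T-t_j)/\la^\gamma$ stays bounded, then
\[
\E\sup_{|b|\leq\mathbf 1_B}\Big|\big\langle\varphi_j,\Op\big(\beta(P)(\eta^\la*b)(X)\big)\varphi_j\big\rangle-\Big(\int\eta\Big)\int\beta(P)b(X)\,d\mu_1\Big|\longrightarrow0 .
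\]
\end{prop}

By linearity, the convergence is uniform for $(\beta,\eta)$ in compact sets. The speckle itself is created in the last few scattering lengths, where the field is a sum of conditionally Gaussian increments. Their variances are averages of the intensity at the scale $\la^\gamma$, which are deterministic in the limit by Proposition \ref{loc}. A martingale central limit theorem concludes the proof. Martingales are also the basis of the white-noise result \cite{GK}.

\section{Existence theory and estimates}\label{exist}

Let $e_{q,s}:=e^{iq\cdot(x+sp)}=e^{iq\cdot x}e^{is\Omega_q(p)}$. The function $\phi(t)=e^{-it\Delta/2}\psi(t)$ solves $d\phi=i\,d\mathbf Y\phi$, where $\mathbf Y(t)=\int_0^tW(ds,x+sp)$ is a Gaussian superposition of the $e_{q,s}$. For a part of the noise with time covariance $c'(s,s')$, the mean square of the increment of $\mathbf Y$ over an interval $I$ is the Fourier multiplier
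\begin{equation}\label{var}
\iint_{I^2}c'(s,s')\int e^{-i(s-s')\Omega_q(p)}\hat R(q)\,dq\,ds\,ds' .
\end{equation}
The inner integral is bounded by $R(0)$. For $|p|\geq2$ it is also $O(\langle(s-s')p\rangle^{-k})$ for all $k$, since $\nabla_q\Omega_q=p+q$. Commuting $e_{q,s}$ with $p$ or $x$ multiplies it by $q$ or $-sq$, so the same computation applies to iterated commutators.

We use the noncommutative Khintchine inequality \cite{LP} in the following form. If $G$ is a centered Gaussian self-adjoint operator with $\|\E G^2\|\leq v^2$ and $\Tr\E G^2\leq nv^2$, $n\geq 1$, then
\begin{equation}\label{NCK}
(\E\|G\|^m)^{1/m}\leq Cv\sqrt{m+\log n},\qquad m\geq1 .
\end{equation}
Operators that are not self-adjoint are handled by dilation. The idea of bounding a Dyson series in operator norm through \eqref{NCK} is due to Black, Drogin and Hern\'andez \cite{BDH}.

\begin{lem}\label{apriori}
Equation \eqref{eq} has a unique solution for each initial value in $\cS$, and $U(t,s)$ is unitary. Let $\psi$ be admissible and $s,t\in[0,T]$.
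\begin{enumerate}
\item $U(t,s)\psi$ is admissible, with H\"older norms in $t$ bounded by powers of $\la$.
\item If $\chi_1(p)$ and $\chi_2(p)$ are smooth cutoffs whose supports are at distance at least $\la^\delta(1+|t-s|)$, with $\delta>0$, then $\chi_1U(t,s)\chi_2\psi$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\varsigma\in(1/2,H)$ and $T\geq2$. For dyadic $\Lambda$, let $\Theta_\Lambda=\theta(x/\Lambda)\theta(p/\Lambda)$ and $\mathbf Y^\Lambda=\Theta_\Lambda\mathbf Y\Theta_\Lambda^*$. Let $M_\Lambda\geq1$ bound the $\varsigma$-H\"older norms, on unit subintervals of $[0,T]$, of $\mathbf Y^\Lambda$ and of its commutators up to order $k$ with $p$ and $x/T$. By \eqref{var}, \eqref{NCK} and Kolmogorov's criterion, $(\E M_\Lambda^m)^{1/m}\leq C_k(m+\log\Lambda T)^{1/2}$.

The Young equation $dU^\Lambda=i\,d\mathbf Y^\Lambda U^\Lambda$ has a unitary solution \cite{Lyo}. On an interval of length $c_kM_\Lambda^{-2}$, its commutators up to order $k$ are bounded by a constant. Multiplying these unitary factors and using the Leibniz rule, we get
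\begin{equation}\label{ad}
\|\ad_{p,x/T}^\alpha U^\Lambda(t,s)\|\leq C_k\big(M_\Lambda^2(1+|t-s|)\big)^{|\alpha|},\qquad|\alpha|\leq k .
\end{equation}
In particular $|U^\Lambda\phi|_k\leq C_k(M_\Lambda T)^{2k}|\phi|_k$.

Next, $\mathbf Y-\mathbf Y^\Lambda=(1-\Theta_\Lambda)\mathbf Y+\Theta_\Lambda\mathbf Y(1-\Theta_\Lambda^*)$. By a Hilbert-Schmidt estimate based on \eqref{var}, its H\"older norm as a map from $|\cdot|_{k+n+C}$ to $|\cdot|_k$ is $O(T^{C(k+n)}\Lambda^{-n})$ in every $L^m(\mathbb P)$. Duhamel's formula then shows that $U^\Lambda\phi$ is almost surely Cauchy in $C^\varsigma([0,T],\cS)$. For admissible data, the distance to the limit is negligible once $\Lambda\geq\la^{A'}$ with $A'$ large. The limit solves the equation, and both items follow from \eqref{ad} with $\Lambda\sim\la^{A'}$. The product rule for Young integrals shows that every solution conserves the $L^2$ norm, which gives uniqueness.
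\end{proof}

The proof also gives $\E|(U(T,0)\zeta^2)(x)|^2\leq C_kT^{Ck}\langle x\rangle^{-2k}$ for $k\geq1$, and similar bounds for the derivatives. The law of $W$ is translation invariant, so the series \eqref{plane} converges to a smooth field. Its sum is the image of $1\in\cS'$ under $U(T,0)$, and is therefore stationary in $x$.

\section{Technical results on one block}\label{block}

We shift the block to $[0,\tau]$ and set $\cU=e^{-i\tau\Delta/2}U(\tau,0)$. We need two settings. In both, $\e^2=\tau\la^{-\gamma}$, and $\chi(p),\chi'(p)$ are smooth cutoffs with values in $[0,1]$.
\begin{itemize}
\item[(I)] The length $\tau$ is given by \eqref{tau}. We take $\chi=1$ for $4\la/\ell\leq|p|\leq\ell\la/4$, with support in $3\la/\ell\leq|p|\leq\ell\la/3$. We take $\chi'=1$ for $2\la/\ell\leq|p|\leq\ell\la/2$, with support in the annulus.
\item[(II)] Here $\tau\sim1/\la$, $\chi=\theta(p/\la)$, $\chi'=\theta(p/3\la)$, and $\ell$ is replaced by $6$.
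\end{itemize}
Setting (II) comes with its own splitting of the noise, and is used only for low momenta.

\paragraph{Commutators.} Let $V_{q,\xi}=e^{i(q\cdot x+\xi\cdot p)}$, and
\[
\|G\|_{(k)}:=\sum_{|\alpha|\leq k}\|\ad^\alpha_{p,x/\tau}G\|,\qquad\omega_m(B):=\sup_{|q|\leq1,\ |\xi|\leq\tau}\|[V_{q,\xi},B]\|_m .
\]
Up to a constant factor, $\|\cdot\|_{(k)}$ is a Banach algebra norm. The quantity $\omega_m$ is a modulus of continuity under phase-space translations. In setting (I), $\omega_\infty(\Op(a))\leq C\vt$ for $a\in S(\vt)$.

\begin{lem}\label{comm}
For $1\leq m\leq\infty$ we have $\|[G,B]\|_m\leq C\|G\|_{(2)}\,\omega_m(B)$. For $m=\infty$ this remains true when $G$ also acts on an auxiliary tensor factor. If $\tau\geq1$, then
\[
|\Tr(\rho[G,A])|\leq C\|G\|_{(2)}\,\omega_\infty(A)\,\omega_1(\rho).
\]
\end{lem}

\begin{proof}
For dyadic $n\geq1$, let $\Pi_nB$ be the average of $V_{nq,n\tau\xi}^*BV_{nq,n\tau\xi}$ against a Schwartz function of $(q,\xi)$ with integral one and compactly supported Fourier transform. The derivatives of this function have mean zero. Together with Bernstein's inequality, this gives
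\[
\|B-\Pi_nB\|_m\leq Cn\,\omega_m(B),\qquad\|\ad^\alpha_{n\tau p,\,nx}\Pi_nB\|_m\leq C^{|\alpha|}n\,\omega_m(B)\quad(\alpha\neq0).
\]
A Littlewood-Paley decomposition for the same group action gives $G=\sum_nG_n$, with
\[
\|\ad^\alpha_{p/n,\,x/n\tau}G_n\|\leq C^{1+|\alpha|}n^{-2}\|G\|_{(2)} .
\]
Two Weyl operators commute up to the factor $e^{\pm i(q\cdot\xi'-q'\cdot\xi)}$. Expanding this exponential, we find for operators with band-limited symbols
\begin{equation}\label{moyal}
[B,G]=\sum_{k\geq1}\frac{(\pm i)^k}{k!}\,\mathrm{prod}\Big((\ad_x\otimes\ad_p-\ad_p\otimes\ad_x)^k(G\otimes B)\Big),
\end{equation}
where $\mathrm{prod}(G\otimes B)=GB$. Hence $[G_n,\Pi_nB]$ and $[G_n,B-\Pi_nB]$ both have norm at most $Cn^{-1}\|G\|_{(2)}\omega_m(B)$. Summing over $n$ proves the first claim, and an auxiliary factor changes nothing in the argument. For the last claim, write
\[
\Tr(\rho[G,A])=\Tr\big((\rho-\Pi_1\rho)[G,A]\big)+\Tr\big([\Pi_1\rho,G](A-\Pi_1A)\big)+\Tr\big(G[\Pi_1A,\Pi_1\rho]\big).
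\]
The first claim controls the first two terms. By \eqref{moyal}, $\|[\Pi_1A,\Pi_1\rho]\|_1\leq C\tau^{-1}\omega_\infty(A)\omega_1(\rho)$.
\end{proof}

\paragraph{The propagator.} Let $Y$ and $Y^{\rm out}$ be the contributions of the inner and outer noises to $\mathbf Y(\tau)$. Let $\Theta=\theta(x/\la^{A'})\chi'(p)$, with $A'$ large compared with the exponents of the admissible vectors under consideration. We write $\tY=\Theta Y\Theta^*$ and $\tY^{\rm out}=\Theta Y^{\rm out}\Theta^*$.

Let $\cin$ be the time covariance of the inner noise, and put $\sigma=s-s'$ and $m=(s+s')/2$. If $m\in(0,\tau)$, an interval that contains $s,s'$ and is not inside the block contains $m$ and an endpoint of the block. Therefore
\begin{equation}\label{cout}
0\leq c(\sigma)-\cin(s,s')\leq c(m)+c(\tau-m),\qquad m\in(0,\tau),\quad\sigma\in\R .
\end{equation}
A computation on the symbols $e^{ik\cdot x}f(p)$ shows that
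\begin{equation}\label{sym}
e_{q,s}^*\Op(a)\,e_{q,s'}=\Op\big(e^{-i\sigma\Omega_q(p)}a(x-mq,p+q)\big).
\end{equation}

\begin{lem}\label{prop}
There is a self-adjoint $Z$, depending only on the noise that acts in the block, with the following properties for all $k$.
\begin{enumerate}
\item For admissible $\psi$, the vector $(\cU-e^{iZ})\chi\psi$ is negligible, and $\|\chi\cU\psi-e^{iZ}\chi\psi\|\prec\e/\la$.
\item $\|\tY\|_{(k)}+\|\tY^{\rm out}\|_{(k)}\prec\e$ and $\|Z-\tY-\tY^{\rm out}\|_{(k)}\prec\e^2$.
\item In setting (I), $\|\tY^{\rm out}\|_{(k)}+\|\E^{\rm in}Z\|_{(k)}\prec\e^3$, where $\E^{\rm in}$ averages over the inner noise.
\item In setting (I), $\E[\tY\otimes\tY]$ and its iterated commutators with $p$ and $x/\tau$, in either factor, have norm $\prec\e^4$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the truncated inner and outer parts of $\mathbf Y(s)$, $0\leq s\leq\tau$. By \eqref{var} and \eqref{NCK}, their increments over an interval $I$ are $\prec v(I)^{1/2}$ in $\|\cdot\|_{(k)}$, with $v(I)=\la^{-\gamma}|I|$. In setting (II) this uses only $|I|^{1+\gamma}\leq C\la^{-\gamma}|I|$. For the outer part in setting (I), \eqref{cout} allows us to take instead
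\[
v(I)=\la^{-1}\int_I\big(c(s)+c(\tau-s)\big)ds,\qquad v([0,\tau])\leq C\tau^\gamma/\la\leq C\e^6 .
\]
These bounds hold simultaneously for all $I$, by a union bound over a polynomially fine grid and the $\varsigma$-H\"older bound of Section \ref{exist}. Since $v$ is additive, interpolation with the H\"older bound shows that the $r$-variation is $\prec\la^{C(2-r)}v([0,\tau])^{1/2}$ for $r<2$ close to $2$.

Solve the Young equation driven by $\Theta\mathbf Y\Theta^*$ in the Banach algebra of $\|\cdot\|_{(k)}$, and let $iZ$ be the logarithm of the solution at time $\tau$. On the event where the solution is not close to $1$, which has negligible probability, put $Z=0$. As $r$ is arbitrary, Young's inequality gives
\[
Z=\tY+\tY^{\rm out}+\frac i2\iint_{s'<s}\big[\Theta\,d\mathbf Y(s)\Theta^*,\Theta\,d\mathbf Y(s')\Theta^*\big]+Z_3,\qquad\|Z_3\|_{(k)}\prec\e^3,
\]
and item 2 follows.

By Lemma \ref{apriori}, the solution issued from $\chi\psi$ stays during the block in the region where $\Theta=1$, up to negligible terms. By interpolation, this is also true in Schwartz and H\"older norms. Duhamel's formula gives the first half of item 1. The same argument applies to a slightly larger cutoff $\chi''$, and $\chi\cU(1-\chi'')\psi$ is negligible. The second half then follows from $\|[\chi,e^{iZ}]\|\prec\e/\la$, which is a case of Lemma \ref{comm}.

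For item 3, consider the double integral. Its mixed inner-outer terms have mean zero, and its outer-outer term is $\prec\e^6$. Let $h$ be the symbol of $\Theta^*\Theta$. By \eqref{sym}, the mean of the inner-inner term is $\Theta\Op(h')\Theta^*$, where
\[
h'=\iint_{s'<s}\cin(s,s')\int\sin(\sigma\Omega_q(p))\,h(x-mq,p+q)\hat R(q)\,dq\,ds\,ds' .
\]
Expand the sine. The term with $\sin(\sigma q\cdot p)$ sees only the part of $h(x-mq,p+q)$ that is odd in $q$, which is $O(\ell/\la)$. The other term contains the factor $\sin(\sigma|q|^2/2)=O(\sigma)$. Integrating by parts in $q$, we find that $h'$ and its derivatives are $\prec\e^2/\la$ near the annulus. This proves item 3.

The operator $\E[Y\otimes Y]$ sends the momenta $(p,p')$ to $(p+q,p'-q)$. With $\Omega=\Omega_q(p)$ and $\Omega'=\Omega_{-q}(p')$, the amplitude is $\hat R(q)$ times
\[
\int_{J\subset[0,\tau]}\Big(\int_Je^{is\Omega}ds\Big)\Big(\int_Je^{is\Omega'}ds\Big)\mathsf n(dJ)=O\Big(\min\big(\tau,|\Omega+\Omega'|^{-1}\big)\,|\Omega\Omega'|^{-\gamma/2}\Big).
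\]
Here we integrated first in the midpoint and then in the length. Since $\Omega+\Omega'=q\cdot(p-p')+|q|^2$, the set $\{|q|\leq1:|\Omega+\Omega'|\leq y\}$ has measure $O(\sqrt y)$. The first factor thus has norm $O(\tau^{1-(1-\gamma)/4})$ in $L^{2/(1-\gamma)}(B(0,1))$. For $p,p'$ in the annulus, the second has norm $\prec\la^{-\gamma}$ in $L^{2/(1+\gamma)}(B(0,1))$. Schur's test gives
\[
\|\E[\tY\otimes\tY]\|\prec\e^2\tau^{-(1-\gamma)/4}\leq C\e^4 .
\]
The commutators of every order are $\prec\e^2$ by item 2. The Landau-Kolmogorov interpolation inequality completes the proof of item 4.
\end{proof}

\paragraph{The mean second-order term.} Define $Q$ by $\Op(Qa)=-\frac12\E[Y,[Y,\Op(a)]]$. Let $\cJ_m$ be defined like $\cJ$, with $a(x,p+q)$ replaced by $a(x-mq,p+q)$.

\begin{lem}\label{gen}
In setting (I), let $a\in S(\vt)$ and $m\in[0,\tau]$. On the annulus,
\begin{align}
Qa-\int_0^\tau\cJ_{m'}a\,dm'&\in\e^4\vt^2S(\vt), & \cJ_ma&\in\la^{-\gamma}\vt^2S(\vt),\label{g1}\\
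\cJ a-\nabla_p\cdot D(p)\nabla_pa&\in\la^{-\gamma}\vt^3S(\vt), & \cJ a-\int\big(a(x,p+q)-a\big)\pi_p(dq)&\in\la^{-\gamma-1}S(\vt).\label{g2}
\end{align}
The constants are bounded by powers of $\ell$. They are bounded when $|p|/\la$ stays in a compact subset of $(0,\infty)$.
\end{lem}

\begin{proof}
By \eqref{sym} and the symmetry in $\sigma$,
\[
Qa=\iint\cin\int\cos(\sigma\Omega_q)\Big[a(x-mq,p+q)-\tfrac12\sum_\pm a(x\pm\tfrac\sigma2q,p)\Big]\hat R(q)\,dq\,ds\,ds' .
\]
Replacing the average over the signs by $a(x,p)$ costs $\ell^C\e^2\vt^2(\la\tau)^{-2}$. Let $I(\sigma,m)$ be the $q$-integral after this replacement, so that $\cJ_ma=\int_\R c(\sigma)I(\sigma,m)d\sigma$. For $|\sigma|\geq1$, we have $I=O(|\sigma p|^{-k})$ by nonstationary phase. For $|\sigma|\leq1$, write
\[
\cos(\sigma\Omega_q)=\cos(\sigma q\cdot p)\cos(\sigma|q|^2/2)-\sin(\sigma q\cdot p)\sin(\sigma|q|^2/2).
\]
The first term sees only the even part in $q$ of the bracket, which is $O(\vt^2)$. The second sees the odd part, which is $O(\vt)$, and it carries a factor $O(\sigma)$. Integrations by parts give
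\[
|I(\sigma,m)|\leq C_k(\vt^2+\vt/|p|)\langle\sigma p\rangle^{-k},
\]
and similar bounds hold for the derivatives. This proves the estimate on $\cJ_m$. By \eqref{cout}, replacing $\cin$ by $c(\sigma)$ on $\{0<m<\tau\}$ costs $\ell^C\vt^2\tau^\gamma/\la$, which completes \eqref{g1}.

For \eqref{g2}, take $m=0$ and expand in $q$ and in $\sigma|q|^2$. We have $D(p)=\frac12\iint c(\sigma)\cos(\sigma q\cdot p)\,q\otimes q\,\hat R\,dq\,d\sigma$. The leading parts of the two terms above are therefore $D:\nabla_p^2a$ and $(\operatorname{div}D)\cdot\nabla_pa$, and the remainders are $O(\la^{-\gamma}\vt^3)$. Dropping only the phase $\sigma|q|^2/2$ gives the last relation.
\end{proof}

\section{Proof of Proposition \ref{mem}}\label{secmem}

We begin with the entropy estimate, which holds in both settings.

\begin{lem}\label{ent}
Let $\psi_i$ be admissible, $\cF_i$-measurable and of norm one. For $j\geq i$, let $\rho_j=\E_i|\psi_j\rangle\langle\psi_j|$ and $r_j=(\chi\rho_j\chi)^{1/2}$. Then
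\[
\e^2\sum_{i\leq j<T/\tau}\omega_2(r_j)^2\prec1 .
\]
\end{lem}

\begin{proof}
\emph{Entropy production.} Let $S_j=-\Tr\rho_j\log\rho_j$. The Gibbs variational principle for the harmonic oscillator and Lemma \ref{apriori} give
\[
0\leq S_j\leq C\log\Tr\big(\rho_j(2+|x|^2+|p|^2)\big)\prec1 .
\]
By the independence of the inner noise, $\rho_{j+1}$ is unitarily equivalent to $\bar\rho=\E^{\rm in}[\cU\rho_j\cU^*]$. Thus $S_{j+1}-S_j$ is the mean relative entropy of $\cU\rho_j\cU^*$ with respect to $\bar\rho$. The relative entropy of $\rho$ with respect to $\rho'$ is at least $-2\log\Tr(\sqrt\rho\sqrt{\rho'})\geq\|\sqrt\rho-\sqrt{\rho'}\|_2^2$, see \cite{CL}. Let a prime denote an independent copy of the inner noise of block $j$, with the same outer noise. Then
\[
\E^{\rm in}\|\cU\sqrt{\rho_j}\,\cU^*-\cU'\sqrt{\rho_j}\,\cU'^*\|_2^2\leq4(S_{j+1}-S_j).
\]
We multiply on the right by $\chi$ and take moduli, using the Araki-Yamagami inequality $\||A|-|B|\|_2\leq\sqrt2\|A-B\|_2$ \cite{AY}. Note that $|\cU\sqrt{\rho_j}\,\cU^*\chi|=|\sqrt{\rho_j}\,\cU^*\chi|$ and $|\sqrt{\rho_j}\chi e^{-iZ}|=e^{iZ}r_je^{-iZ}$. Lemma \ref{prop}(1) then yields
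\[
\E^{\rm in}\|e^{iZ}r_je^{-iZ}-e^{iZ'}r_je^{-iZ'}\|_2^2\leq C(S_{j+1}-S_j)+M\e^2\la^{-2},
\]
where $M\prec1$ may change from line to line. By Lemmas \ref{comm} and \ref{prop}(2),
\[
\big\|e^{iZ}r_je^{-iZ}-r_j-i[\tY+\tY^{\rm out},r_j]\big\|_2\prec\e^2\omega_2(r_j).
\]
The outer term is the same in the two copies and cancels. Since $(Y-\tY)r_j$ is negligible, we obtain
\begin{equation}\label{prod}
\E^{\rm in}\|[Y,r_j]\|_2^2\leq C(S_{j+1}-S_j)+M\e^2\la^{-2}+M\e^4\omega_2(r_j)^2 .
\end{equation}

\emph{Coercivity.} We claim that
\begin{equation}\label{coer}
\E^{\rm in}\|[Y,r_j]\|_2^2\geq C^{-1}\ell^{-\gamma}\e^2\omega_2(r_j)^2 .
\end{equation}
Let $r(p,p')$ be the momentum kernel of $r_j$. Put $\Omega=\Omega_q(p)$, $\Omega'=\Omega_q(p')$ and $\sinc y=\sin y/y$. The left-hand side is the integral of
\[
l^2\big|e^{im(\Omega-\Omega')}\sinc(l\Omega/2)\,r(p,p')-\sinc(l\Omega'/2)\,r(p+q,p'+q)\big|^2
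\]
against $\hat R(q)\,dq\,dp\,dp'\,\mathsf n(dJ)$, over $J\subset[0,\tau]$. Keep only $m\in[\tau/4,3\tau/4]$ and $l\in[l_0,2l_0]$, with $l_0=1/(20\ell\la)$. Let $z=\min(1,\tau|q\cdot(p-p')|)$. Wherever one of the two values of $r$ is nonzero, both $\sinc$ factors lie in $[1/2,1]$ and differ by $O(z)$.

The variance in $m$ of $e^{im(\Omega-\Omega')}$ is at least $z^2/C$. Hence the average in $m$ of the squared modulus controls $z^2|r(p,p')|^2$. Since $|e^{im(\Omega-\Omega')}-1|\leq2z$, it then also controls $|r(p,p')-r(p+q,p'+q)|^2$. As $\hat R$ is positive near $0$, the left-hand side of \eqref{coer} is at least $C^{-1}\tau l_0^\gamma$ times
\[
\iint\min(1,\tau|p-p'|)^2|r(p,p')|^2dp\,dp'+\int\|[e^{iq\cdot x},r_j]\|_2^2\,\hat R(q)dq .
\]
The first term controls $\|[e^{i\xi\cdot p},r_j]\|_2^2$ for $|\xi|\leq\tau$. The second controls $\|[e^{iq\cdot x},r_j]\|_2^2$ for all $|q|\leq1$, because this norm is subadditive in $q$. This proves \eqref{coer}.

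Outside an event of negligible probability, \eqref{coer} absorbs the last term of \eqref{prod}. We sum over $j$ and use $(T/\tau)\e^2\la^{-2}=1$.
\end{proof}

We now prove the proposition, in setting (I).

\paragraph{Reduction to the annulus.} For block $j$, let $\tilde a_m(x,p)=a_{t_j+m}(x+mp,p)$ and $A=\Op(\tilde a_\tau)$. Then $\cE(a)=\sum_j\langle\psi_j,B_j\psi_j\rangle$, where
\[
B_j=\cU^*A\,\cU-\Op(\tilde a_0+\cR_j),\qquad\tilde a_0+\cR_j=\tilde a_\tau+\int_0^\tau\cJ_m\tilde a_m\,dm .
\]
We first bound $B_j(1-\chi)\psi_j$. By Lemma \ref{apriori}, momenta change by much less than $\la/\ell$ during a block. The high-momentum part of $(1-\chi)\psi_j$ therefore gives a negligible contribution. On the low-momentum part, $B_j$ is the difference between the true and the free Heisenberg evolutions of $a^0(x/L)$. This function commutes with $W$, so each evolution changes it by at most $C\tau\la/(\ell L)$ there. Summing over $j$, we see that replacing $\psi_j$ by $\chi\psi_j$ costs $C/\ell$ plus a negligible term, and only a negligible term if $a^0=0$.

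Next, $\tilde a_\tau-\tilde a_m\in\e^2\vt^2S(\vt)$. By \eqref{g1} and Lemma \ref{prop}(1), the number $\langle\chi\psi_j,B_j\chi\psi_j\rangle$ differs by $\prec\e^4\vt^2$ from
\[
d_j:=\Big\langle\chi\psi_j,\Big(e^{-iZ}Ae^{iZ}-A+\tfrac12\E[\tY,[\tY,A]]\Big)\chi\psi_j\Big\rangle .
\]
These differences add up to $\prec\e^2N$. It remains to estimate $\sum_jd_j$.

\paragraph{Size of one term.} We use the identity
\begin{equation}\label{tay}
e^{-iZ}Ae^{iZ}-A=-i[Z,A]-\int_0^1(1-y)\big[Z,e^{-iyZ}[Z,A]e^{iyZ}\big]dy .
\end{equation}
By Lemmas \ref{comm} and \ref{prop}, $d_j$ differs from $\langle\chi\psi_j,-i[\tY,A]\chi\psi_j\rangle$ by $\prec\e^2\vt$. The conditional mean square of the latter is at most $\|\E([\tY,A]\otimes[\tY,A])\|$. This norm is $\prec\e^4\vt^2$, by Lemma \ref{prop}(4) and Lemma \ref{comm} applied in each factor. Hence
\begin{equation}\label{one}
(\E_jd_j^2)^{1/2}\prec\e^2\vt .
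\end{equation}

\paragraph{Conditional drift.} Let $i\leq k\leq j$, and let $\rho=r_j^2$ be as in Lemma \ref{ent}, with starting time $t_k$. Then $\omega_1(\rho)\leq2\omega_2(r_j)$. By \eqref{tay},
\begin{multline*}
\E_kd_j=-i\Tr\big(\rho[\E^{\rm in}Z,A]\big)\\
+\E^{\rm in}\int_0^1(1-y)\Tr\Big([Z,\rho]\,e^{-iyZ}[Z,A]e^{iyZ}-[\tY,\rho][\tY,A]\Big)dy .
\end{multline*}
Lemmas \ref{comm} and \ref{prop} show that both terms are $\prec\e^3\vt\,\omega_2(r_j)$. The Cauchy-Schwarz inequality and Lemma \ref{ent} give
\begin{equation}\label{drift}
\big|\E_k(d_k+\dots+d_{k+m-1})\big|\prec\e^2\vt\sqrt m .
\end{equation}

\paragraph{Summation.} We use the dyadic argument of \cite{MW,PU}. Let $V(m)$ be the largest $L^2$ norm, conditionally on $\cF_i$, of a sum of at most $m$ consecutive $d_j$. Split such a sum into two halves, and apply \eqref{drift} to the cross term. With $M\prec1$ independent of $m$, we get
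\[
V(2m)^2\leq2V(m)^2+2V(m)M\e^2\vt\sqrt m,\qquad\text{hence}\qquad\frac{V(2m)}{\sqrt{2m}}\leq\frac{V(m)}{\sqrt m}+M\e^2\vt .
\]
Starting from \eqref{one} and iterating $O(\log\la)$ times, we find $V(n-i)\prec\e^2\vt\sqrt{n-i}=\e\sqrt N$. This proves Proposition \ref{mem}.\qed

\medskip
The proposition extends by homogeneity to admissible vectors that are not normalized. We normalize the vector when its norm exceeds a large negative power of $\la$, and use a trivial bound otherwise. For $a^0=0$ and any $\delta,k>0$, this gives
\begin{equation}\label{hom}
\E|\cE(a)|\leq C\la^\delta\e(1+N)\,\E\|\psi_i\|^2+C\la^{-k}.
\end{equation}
The next corollary allows us to cut a wave into pieces.

\begin{cor}\label{cut}
Let $(a^k)$ be finitely many test families. Suppose that, uniformly in the signs, $a=\sum_k\pm a^k$ is a test family with $N\leq C$, and that $\sum_j\|\Op(\cR_j)\|\leq\varrho$ for both $a$ and $a^2$. With $U=U(t_n,t_i)$ and $\psi_i$ as in Proposition \ref{mem},
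\[
\sum_k\E\big\|\Op(a^k_{t_n})U\psi_i-U\Op(a^k_{t_i})\psi_i\big\|^2\leq C\varrho+o(1).
\]
\end{cor}

\begin{proof}
Let $A_n=\Op(a_{t_n})$ and $A_i=\Op(a_{t_i})$. The left-hand side is the average over the signs of
\[
\E\big[\langle U\psi_i,A_n^2U\psi_i\rangle-2\operatorname{Re}\langle UA_i\psi_i,A_nU\psi_i\rangle+\langle\psi_i,A_i^2\psi_i\rangle\big].
\]
Apply Proposition \ref{mem} to $a^2$ and, after polarization, to $a$. Each of the three brackets has mean $\E\langle\psi_i,A_i^2\psi_i\rangle+O(\varrho)+o(1)$.
\end{proof}

\section{Proof of Proposition \ref{kin}}\label{seckin}

\paragraph{Low momenta.} Fix $0<\delta<1-\gamma$, let $B_\delta=\{|p|\leq\la^{1-\delta}\}$, and apply Lemma \ref{ent} in setting (II) with $i=0$. The average over $j$ of $\omega_2(r_j)^2$ is $\prec\la^{-2}$. For every $k\in\R^d$,
\[
\|\mathbf 1_{B_\delta}(p)\,r_j\|_2\leq\|\mathbf 1_{B_\delta+k}(p)\,r_j\|_2+(1+|k|)\,\omega_2(r_j).
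\]
Take the square and average over about $\la^{\delta/2}$ disjoint translates with $|k|\leq C\la^{1-\delta/2}$. Since $\|r_j\|_2\leq1$,
\[
\Tr\big(\mathbf 1_{B_\delta}(p)\rho_j\big)\leq C\la^{-\delta/2}+C\la^{2-\delta}\omega_2(r_j)^2 .
\]
Thus the average over $j$ of $\E\|\mathbf 1_{B_\delta}(p)\psi_j\|^2$ tends to zero. By Lemma \ref{apriori}(2), the same is true on the grid of setting (I), for the ball of half the radius. A diagonal argument in $\delta$ gives a function $\ell\to\infty$, $\ell=\la^{o(1)}$, such that
\begin{equation}\label{low}
\E\int_0^1\mu_t^\la(|P|\leq20/\ell)\,dt\longrightarrow0 .
\end{equation}
We fix this $\ell$, and we work in setting (I) from now on.

\paragraph{The limiting equation.} For $a\in\cD$, let
\[
a^\ell=a(X,0)+\big(1-\theta(\ell P/10)\big)\big(a-a(X,0)\big).
\]
This is a test family with $\vt=\ell/\la$ and $N\leq\ell^2$. Near $P=0$ we have $\partial_P^\alpha(a-a(X,0))=O(|P|^{2+\gamma-|\alpha|})$. Hence $\cA a^\ell-\cA a$ is bounded uniformly in $\ell$, and it is supported in $\{|P|\leq20/\ell\}$. By \eqref{g2}, $\Op(\cR_j)=(\tau/T)(\Op(\cA a^\ell)+o(1))$. For these symbols, the Weyl and Husimi averages differ by $O(\ell^C/\la)$. Proposition \ref{mem} and \eqref{low} therefore give, uniformly in $t$,
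\begin{equation}\label{weak}
\E\Big|\mu^\la_t(a)-\mu_0(a)-\int_0^t\mu_s^\la(\cA a)\,ds\Big|\longrightarrow0 .
\end{equation}

Let $E_\la$ be events whose probabilities stay away from zero along some sequence $\la\to\infty$. By \eqref{weak}, the deterministic measures $\E[\mu_t^\la|E_\la]$ are asymptotically equicontinuous in $t$, and each of their vague limits solves \eqref{FP}. Testing with $\theta(X/n^2)\theta(P/n)$ and letting $n\to\infty$ shows that the limits have mass one. By Lemma \ref{diff}, they equal $\mu_t$. This would be impossible for $E_\la=\{\pm(\mu_t^\la(a)-\mu_t(a))>\varrho\}$ with $\varrho>0$, so the probabilities of these events tend to zero.\qed

\section{Proof of Proposition \ref{loc}}\label{secloc}

We may take $\beta$ and $\eta$ real. Let $s=1-t/T$ be the remaining distance, and let $u_j=(T-t_j)/\la^\gamma$. We fix $s_0$ small and $K$ large, and let $\la\to\infty$ first. The plan is to construct an approximate backward solution $a_s^b$, linear in $b$, and to show that its average is almost constant in $s$, uniformly in $b$.

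\paragraph{The test functions.} Let $g_{s,P}$ be the centered Gaussian density with covariance $\frac23s^3D(P)$. For $K\la^{-2}\leq s\leq s_0$, set
\[
a_s^b(X,P)=f(s,X+sP,P),\qquad f(s,\cdot,P)=\beta(P)\,g_{s,P}*b .
\]
Then $\partial_sf=s^2D:\nabla_X^2f$ and $|\partial_P^\alpha\partial_X^{\alpha'}f|\leq Cs^{-3|\alpha'|/2}$. The terms with two $X$-derivatives cancel in $(\cA-\partial_s)a_s^b$, so that
\begin{equation}\label{param}
a_s^b\in S(\vt_s),\qquad(\cA-\partial_s)a_s^b\in s^{-1/2}S(\vt_s),\qquad\vt_s:=\la^{-1}s^{-1/2}.
\end{equation}
By \eqref{g2}, the residuals over a range $s\in[s'',s']$ satisfy
\begin{equation}\label{res}
\sum\|\Op(\cR)\|\leq C\int_{s''}^{s'}\big(s^{-1/2}+\la^{-1}s^{-3/2}\big)ds\leq C\big(s_0^{1/2}+K^{-1/2}\big).
\end{equation}

For $s=v\la^{-2}$ with $u_j\leq v\leq K$, we use instead
\[
f(s,\cdot,P)=\beta(P)\,(\nu_{v,P}*\eta)^\la*b,\qquad\hat\nu_{v,P}(\xi)=\exp\Big(-\int_{u_j}^v\!\!\int\big(1-\cos(v'q\cdot\xi)\big)\pi_P(dq)\,dv'\Big).
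\]
Here $\nu_{v,P}$ is the compound Poisson law of the displacement caused by the remaining collisions. This defines a test family with $\vt=1$. By the last relation in \eqref{g2}, its residuals add up to $O_K(1/\la)$. Its average at $v=u_j$ is the bracket in the statement of the proposition.

The two families match at $s=K\la^{-2}$, up to the factor $\int\eta$. Indeed, $\hat\nu_{K,P}(\xi)\leq\exp(-C^{-1}K\min(1,K^2|\xi|^2))$ for large $K$. After a dilation by $K^{3/2}$, the Fourier transform of $\nu_{K,P}*\eta$ therefore converges in $L^1$ to that of $(\int\eta)g_{1,P}$. Together with tightness, this gives
\[
\sup_{P\in\operatorname{supp}\beta}\Big\|\nu_{K,P}*\eta-\Big(\int\eta\Big)g_{K,P}\Big\|_{L^1}\longrightarrow0\qquad(K\to\infty).
\]
The two operators thus differ in norm by a quantity that vanishes when $\la\to\infty$ and then $K\to\infty$, uniformly in $b$.

\paragraph{One stage.} Let $\delta=\kappa/(10d)$. Divide $[K\la^{-2},s_0]$ into at most $1+2/\delta$ ranges $[s'',s']$ with $s'/s''\leq2\la^\delta$, and add the last range $[u_j\la^{-2},K\la^{-2}]$. Fix one of these ranges. Let $\psi$ be the wave at $s'$, and $U$ the propagator from $s'$ to $s''$. We claim that
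\begin{equation}\label{stage}
\E\sup_b\big|\langle U\psi,\Op(a^b_{s''})U\psi\rangle-\langle\psi,\Op(a^b_{s'})\psi\rangle\big|\leq C\big(s_0^{1/2}+K^{-1/2}\big)+o(1).
\end{equation}

Let $h=\la^\delta s'^{3/2}$, let $\beta'\in C_c^\infty(\R^d\setminus0)$ be real and equal to one near $\operatorname{supp}\beta$, and set
\[
\zeta^k_s=\zeta\big((X+sP)/h-k\big)\beta'(P),\qquad b_k=b\,\mathbf 1_{Q_k}.
\]
Here $Q_k$ is a cube centered at $hk$ whose side is a large multiple of $h$. Only polynomially many $b_k$ are nonzero. The convolution kernels above are negligible at distances larger than $h$, so the symbol calculus gives, uniformly in $b$,
\[
\Op(a_s^b)=\sum_k\Op(\zeta^k_s)\Op(a_s^{b_k})\Op(\zeta_s^k)+o(1).
\]
The $\zeta^k_s$ are invariant under free transport, and their signed sums have parameter $\vt=\la^{-1}(1+\la^{-\delta}s'^{-1/2})$. By \eqref{g1}, Corollary \ref{cut} applies with $\varrho=C(s'+\la^{-2\delta})$. Put $\psi^k=\Op(\zeta^k_{s'})\psi$, so that $\sum_k\|\psi^k\|^2\leq C$. By the Cauchy-Schwarz inequality, the left-hand side of \eqref{stage} is at most
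\[
\sum_k\E\sup_b\big|\langle U\psi^k,\Op(a^{b_k}_{s''})U\psi^k\rangle-\langle\psi^k,\Op(a^{b_k}_{s'})\psi^k\rangle\big|+C\sqrt{s'}+o(1).
\]
Each difference is the sum of the residual terms and of the error $\cE_k(a^{b_k})$ of Proposition \ref{mem} for the initial value $\psi^k$. The residuals are controlled by \eqref{res}, or by $O_K(1/\la)$ in the last range. By linearity,
\[
\sup_b|\cE_k(a^{b_k})|\leq\int_{Q_k}|\cE_k(a^{\delta_X})|\,dX,
\]
where $\delta_X$ is the Dirac mass. The family $\la^{-5d\delta/2}h^da^{\delta_X}$ is a test family with $a^0=0$ and $N\leq C\la^\delta$. By \eqref{hom},
\[
\sum_k\E\sup_b|\cE_k(a^{b_k})|\leq C\la^{4d\delta}\e+o(1)=o(1).
\]
This proves \eqref{stage}.

\paragraph{The macroscopic end.} The functions $a^b_{s_0}$ form a precompact subset of $\cS(\R^{2d})$. By Proposition \ref{kin}, their averages at $s=s_0$ converge to $\mu_{1-s_0}(a^b_{s_0})$, uniformly in $b$ and in $L^1(\mathbb P)$. For continuous $b$, It\^o's formula for $(X_t,P_t)$ and \eqref{param} give
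\[
\Big|\mu_{1-s_0}(a_{s_0}^b)-\int\beta(P)b(X)\,d\mu_1\Big|\leq Cs_0^{1/2}\sup|b| .
\]
The $X$-marginal of $\beta\mu_1$ is thus a limit in total variation of absolutely continuous measures, and the inequality extends to Borel functions $b$. Since $\mu_1(P=0)=0$, it follows that $\mu_1=dX\,F_X(dP)$. We add the finitely many estimates \eqref{stage} and let $\la\to\infty$, then $K\to\infty$ and $s_0\to0$.\qed

\section{Proof of Theorem \ref{th2}}\label{secbeam}

The first item follows from Propositions \ref{kin} and \ref{loc}. We prove the second.

\paragraph{Martingale representation.} Fix a real $\beta\in C_c^\infty(\R^d\setminus0)$ and $K>1$. Consider the $O(K\e^{-2})$ blocks with $u_j=(T-t_j)/\la^\gamma\leq K$, and the Fourier multipliers $\beta_j=\beta(P)e^{-\Sigma(P)u_j/2}$. Let $Y_j$ be the operator $Y$ of block $j$, conjugated by the free flow so that it acts on $\varphi_j$. Set
\[
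\xi_j:=i\beta_{j+1}Y_j\varphi_j .
\]
Given $\cF_j$, this is a centered Gaussian field.

By Lemma \ref{prop}, $e^{iZ}-1-i\tY$ has norm $\prec\e^2$, and its mean over the inner noise is $-\frac12\E\tY^2$ up to $\prec\e^3$. By \eqref{var} and \eqref{cout}, $\E Y^2=\e^2(\Sigma(P)+o(1))$ on the support of $\beta$. Therefore $\beta_{j+1}\varphi_{j+1}-\beta_j\varphi_j-\xi_j$ is the sum of a martingale difference of norm $\prec\e^2$ and of a term $o(\e^2)$. Summing over $j$, we find in $L^2(\mathbb P\otimes dx)$
\begin{equation}\label{rep}
\beta(P)\psi(T)=\sum_{1/K\leq u_j\leq K}\xi_j+O(e^{-K/C})+O(K^{-1/2})+o(1).
\end{equation}
The first error is the damped initial value. The second comes from the orthogonal terms with $u_j<1/K$.

\begin{lem}\label{cov}
Let $\xi_j^y(X)=L^{d/2}\xi_j(LX+y/\la)$, and let $B$ be a ball. Uniformly for $1/K\leq u_j\leq K$, we have in $L^1(\mathbb P\otimes\mathbf 1_BdX)$
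\[
\e^{-2}\,\E_j\big[\xi_j^y\overline{\xi_j^{y'}}\big](X)=\int e^{iP\cdot(y-y')}\beta^2\,\Sigma e^{-\Sigma u_j}F_X(dP)+o(1),\qquad\e^{-2}\,\E_j\big[\xi_j^y\xi_j^{y'}\big](X)=o(1).
\]
Moreover, the conditional covariances of $\xi_j^y(X)$ with $\xi_j^{y'}(X')$ and with its conjugate are $o(\e^2)$ in $L^1(\mathbb P\otimes\mathbf 1_{B^2}dXdX')$.
\end{lem}

We postpone the proof and conclude. Let $X,X'$ be uniform on $B$, independent of each other and of the medium. Take a real linear functional of the values of $\sum_j\xi_j^{y_i}$ at $X$ and $X'$, $i\leq n$. It is a martingale $\mathcal M$ whose increments are conditionally Gaussian, with predictable variances $v_j$. By Lemma \ref{cov} and $u_j-u_{j+1}=\e^2$, the sum $\sum_jv_j$ converges in probability to a function $V(X,X')$. This function is the variance of the same functional of two independent fields $\cG$, with spectral measures
\[
\beta^2\big(e^{-\Sigma/K}-e^{-\Sigma K}\big)F_X\qquad\text{and}\qquad\beta^2\big(e^{-\Sigma/K}-e^{-\Sigma K}\big)F_{X'} .
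\]
Stop $\mathcal M$ before $\sum v_j$ exceeds $V+1$. Then $\exp(i\mathcal M+\frac12\sum v_j)$ is, given $(X,X')$, a bounded martingale of mean one. Hence $\E[e^{i\mathcal M}|X,X']\to e^{-V/2}$ in probability.

We now let $K\to\infty$ in \eqref{rep}, and then let $\beta$ increase to $1$ on $\R^d\setminus0$. The last step is allowed because $\E\|(1-\beta)\psi(T)\|^2\to\int(1-\beta)^2f_*\,dP$. We conclude that, jointly with $(X,X')$, the rescaled fields around $X$ and $X'$ converge in law to $\cG_{F_X}$ and $\cG_{F_{X'}}$, and that these limits are conditionally independent. The mean of the integral in the theorem thus converges to the stated limit, and its variance tends to zero.\qed

\begin{proof}[Proof of Lemma \ref{cov}]
We start with the last assertion, for which it is enough to bound the two kernels in $L^2(dx\,dx')$. By Lemma \ref{prop}(4), $\|\E_j[\xi_j\otimes\xi_j]\|\prec\e^4$. For any vectors $\phi,\phi'$,
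\[
\E|\langle\phi',\tY\phi\rangle|^2=\big\langle\phi'\otimes\phi,\E[\tY\otimes\tY]\,\phi\otimes\phi'\big\rangle\prec\e^4\|\phi\|^2\|\phi'\|^2 .
\]
If $\xi_j'$ is a conditionally independent copy of $\xi_j$, it follows that $\|\E_j[\xi_j\otimes\bar\xi_j]\|^2=\E_j|\langle\xi_j',\xi_j\rangle|^2\prec\e^6$. Both norms are therefore $o(\e^2)$.

For the first two assertions, we separate variables. Parametrize the intervals of the block by their midpoint $T-m$ and their length $v/\la$. Let $\hat w(dJ,dq)$ be the spectral measure of $w$ in $x$. Then
\[
Y_j=\la^{-1}\int e_{q,-m}\;v\sinc\Big(\frac{v\,\Omega_q(p)}{2\la}\Big)\,\hat w(dJ,dq).
\]
The intensity of $\la^{-1}\hat w$ is $\la^{-\gamma}dm\,\mathsf m(dv,dq)$, with $\mathsf m=c_1v^{\gamma-3}\hat R(q)\,dv\,dq$. Let $k_P(v,q)=v\sinc(vq\cdot P/2)$, so that $\|k_P\|^2_{L^2(\mathsf m)}=\Sigma(P)$. The map $P\mapsto k_P$ is continuous into $L^2(\mathsf m)$, and the multiplier in $Y_j$ converges to $k_P$ in $L^2(\mathsf m)$, locally uniformly in $P\neq0$. Both facts follow from pointwise convergence and convergence of the norms.

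Given $\varrho>0$, we can thus approximate $k_P$ within $\varrho$, near $\operatorname{supp}\beta$, by a finite sum $\sum_n\alpha_n(v,q)h_n(P)$. We take $\alpha_n$ and $h_n$ real and smooth, with compact supports avoiding $v=0$, $q=0$ and $P=0$. Put $\phi_n=h_n\beta_{j+1}\varphi_j$. Up to an error of conditional mean square norm $(C\varrho^2+o(1))\e^2$,
\[
\xi_j(x)=\frac i\la\sum_n\int\alpha_n(v,q)\,e^{iq\cdot x-im|q|^2/2}\,\phi_n(x-mq)\,\hat w(dJ,dq).
\]
This error changes the covariances by $O(\varrho\e^2)+o(\e^2)$ in $L^1$. As the lengths are now $O(1/\la)$, we may let $m$ run over the whole block. Note that $m/\la^\gamma$ stays in a compact subset of $(0,\infty)$. Write $\phi_n^y=e^{iP\cdot y}\phi_n$.

Up to factors $e^{iq\cdot(y-y')/\la}=1+o(1)$, the covariance with a conjugate is
\[
\la^{-\gamma}\sum_{n,n'}\int dm\int\eta_{nn'}(q)\,\big(\phi_n^y\overline{\phi_{n'}^{y'}}\big)(x-mq)\,dq,\qquad\eta_{nn'}(q)\,dq=\int_v\alpha_n\alpha_{n'}\,\mathsf m(dv,dq).
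\]
Integrate it against $b(x/L)$. By the symbol calculus, we obtain brackets of the form in Proposition \ref{loc}, with the momentum factor $h_nh_{n'}\beta_{j+1}^2e^{iP\cdot(y-y')}$ and a dilate of $\eta_{nn'}$. The supremum over $b$ is the $L^1$ norm on $B$. Since $\sum_{n,n'}h_nh_{n'}\int\eta_{nn'}=\Sigma+O(\varrho)$, the first assertion follows when $\varrho\to0$.

In the covariance without a conjugate, $q$ is paired with $-q$ and the two phases add. The substitution $z=mq$ turns it into a finite sum of terms
\[
\la^{-\gamma}\int\phi_n^y(x-z)\,\phi_{n'}^{y'}(x+z)\Big(\int m^{-d}\,\tilde\eta(z/m)\,e^{-i|z|^2/m}dm\Big)dz,\qquad\tilde\eta\in C_c^\infty(\R^d\setminus0).
\]
On the support of $\tilde\eta(z/m)$, the derivative in $m$ of the phase is bounded away from zero. One integration by parts shows that the inner integral is $O(\la^{-\gamma d})$, and it vanishes for $|z|\geq C\la^\gamma$. Each term therefore has norm $O(\la^{-\gamma})=O(\e^2/\tau)$ in $L^1(dx)$. This proves the second assertion.
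\end{proof}

\section{Proof of Theorem \ref{th1}}\label{secplane}

We compare the plane wave with a wide beam. Fix $K$ large, and let $\zeta_K=\zeta(x/KL)$ and $\theta_K=\theta(p/\la\sqrt K)$. Let $\psi^\sharp=\sum_{|k|\leq r}\zeta^2(\cdot-k)$, with $r=2KL\la^A$ and $A$ large. By the bound at the end of Section \ref{exist}, $U(T,0)\psi^\sharp-u(T)$ is negligible in mean square on $\{|x|\leq r-\sqrt r\}$. Conservation of the $L^2$ norm and stationarity then give
\begin{equation}\label{mass}
\E|u(T,0)|^2\leq1+o(1).
\end{equation}

Apply Corollary \ref{cut} on $[0,T]$ to $\psi^\sharp/\|\psi^\sharp\|$, with $\vt=1/\la$ and
\[
a^k=\zeta(X/K-k)\,\theta(P/\sqrt K),\qquad|k|\leq\la^A .
\]
For every signed sum $a$, we have $|\cA a|+|\cA(a^2)|\leq CK^{-1/2}$. By \eqref{g2} we can take $\varrho=CK^{-1/2}+o(1)$. The symbol calculus allows us to replace $\Op(a^k)$ by $\zeta(x/KL-k)\theta_K$. All these operators are localized well inside $\{|x|\leq r-\sqrt r\}$. By stationarity, the terms of the sum are then equal up to negligible errors. Their number is comparable to $\|\psi^\sharp\|^2/\|\zeta_K\|^2$, so that
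\[
\E\big\|\zeta_K\theta_Ku(T)-U(T,0)\zeta_K\big\|^2\leq\big(CK^{-1/2}+o(1)\big)\|\zeta_K\|^2 .
\]
Since $U(T,0)$ is unitary, this implies $\E|\theta_Ku(T)(0)|^2\geq1-CK^{-1/4}-o(1)$. We have $(1-\theta)^2\leq1-\theta^2$, so \eqref{mass} allows us to remove $\theta_K$:
\begin{equation}\label{comp}
\E\big\|\zeta_Ku(T)-U(T,0)\zeta_K\big\|^2\leq\big(CK^{-1/4}+o(1)\big)\|\zeta_K\|^2 .
\end{equation}

Let $X'$ be uniform on a ball where $\zeta$ stays away from zero, and independent of the medium. Apply Theorem \ref{th2} to the wide beam with $f_0=K^{-d/2}\zeta(\cdot/K)$. Jointly with $X'$, the field
\[
y\mapsto\zeta(X')^{-1}\big(U(T,0)\zeta_K\big)(KLX'+y/\la)
\]
converges in finite-dimensional distributions to $\cG_F$, where
\[
F(dP)=\zeta(X')^{-2}\,\E\big[\zeta^2(X'-X_1/K)\,;\,P_1\in dP\,\big|\,X'\big]
\]
and $(X_t,P_t)$ starts from the origin. As $K\to\infty$, this measure tends to $f_*(P)dP$. By \eqref{comp}, the same field is close in mean square to $u(T,KLX'+y/\la)$, with an error that vanishes when $\la\to\infty$ and then $K\to\infty$. By stationarity, the latter field has the law of $u(T,y/\la)$. This proves the convergence to $\cG_{f_*}$.

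Finally, $\E|\cG_{f_*}(0)|^2=1$. Together with \eqref{mass}, this shows that $|u(T,0)|^2$ is uniformly integrable as $T\to\infty$, and the second moments converge.\qed

\end{document}
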